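\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Gd}{\widehat{\Gamma}_d}
\newcommand{\F}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CX}{\mathcal X}
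\newcommand{\FB}{\mathfrak B}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\ }

\title{Hypergraph Isomorphism for Groups with Restricted\\ Composition Factors Is Fixed-Parameter Tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a permutation group on $n$ points whose composition factors embed into $S_d$.
Neuen showed that the isomorphisms in $\Gamma$ between two hypergraphs with $m$ edges can be found in time $(n+m)^{O((\log d)^c)}$, and asked whether the exponent of $m$ can be made constant.
We answer this positively by a reduction to string isomorphism.
Combined with a recent algorithm for strings, it gives the running time $n^{O(\log d)}m^{O(1)}$.

We then show that the exponent of $n$ can be made constant as well: the problem can be solved in time $2^{d^{O(1)}}(n+m)^{O(1)}$.
In particular, graph isomorphism is fixed-parameter tractable when parameterized by the maximum degree.
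\end{abstract}

\section{Introduction}

Luks's polynomial-time isomorphism test for graphs of bounded degree \cite{Luks82} and Babai's quasipolynomial-time test for all graphs \cite{Babai16} both solve a more general task.
Given generators for a group $\Gamma\le\Sym(V)$ and two objects defined on $V$, they find the elements of $\Gamma$ that map the first object to the second.
For colorings of $V$ this is the \emph{String Isomorphism Problem}.
For families $\CE,\CE'\subseteq 2^V$ it is the \emph{Hypergraph Isomorphism Problem}.
We write $n=|V|$ and $m=|\CE|$.
In applications to sparse graphs, $\Gamma$ lies in the class $\Gd$ of groups whose composition factors embed into $S_d$.

For $\Gd$-groups, Miller \cite{Miller83} solved the hypergraph problem in time $(n+m)^{O(d)}$, and Schweitzer and Wiebking \cite{SW19} in time $n^{O(d)}m^{O(1)}$.
Grohe, Neuen and Schweitzer \cite{GNS18} solved the string problem in time $n^{O((\log d)^c)}$, and Neuen \cite{Neuen20} extended this to hypergraphs with the bound $(n+m)^{O((\log d)^c)}$.
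A recent preprint of Hajiaghayi and JafariRaviz \cite[Theorem~1.3]{HJ26} improves the bound for strings to $n^{O(\log d)}$.

These results leave two questions.
First, is there an algorithm for hypergraphs with running time $n^{O((\log d)^c)}m^{O(1)}$?
This is asked in \cite{Neuen20}, and for $d=n$ by Babai \cite{Babai18} (see also \cite{Wiebking20}).
Second, does $d$ have to appear in the exponent of the input size at all?
For graphs of maximum degree $d$ this question goes back to Downey and Fellows \cite{DF99} and is repeated in \cite{GNS18,GN21,Wiebking20}.

\paragraph{Results.}
We settle both questions.
All algorithms are deterministic and return the entire coset of isomorphisms.
Since the classes $\Gd$ grow with $d$, we assume $d\ge6$.

\begin{theorem}\label{thm:edges}
The Hypergraph Isomorphism Problem for $\Gd$-groups can be solved in time $n^{O(\log d)}m^{O(1)}$ with an oracle for the String Isomorphism Problem for $\Gd$-groups on $n^{O(1)}$ points.
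\end{theorem}

Answering the oracle calls by \cite{GNS18} gives the bound $n^{O((\log d)^c)}m^{O(1)}$ asked for in \cite{Neuen20}.
Answering them by \cite{HJ26} gives more.

\begin{corollary}\label{cor:edges}
The Hypergraph Isomorphism Problem can be solved in time $n^{O(\log d)}m^{O(1)}$ for $\Gd$-groups, and in time $n^{O(\log n)}m^{O(1)}$ for arbitrary groups.
\end{corollary}

Our second theorem is new even for strings.
Its proof does not use \cite{Babai16} or \cite{HJ26}.

\begin{theorem}\label{thm:fpt}
The Hypergraph Isomorphism Problem for $\Gd$-groups can be solved in time $2^{d^{O(1)}}(n+m)^{O(1)}$.
\end{theorem}

The two bounds are incomparable.
We do not obtain their common strengthening $2^{(\log d)^{O(1)}}(n+m)^{O(1)}$.

For Theorem~\ref{thm:edges}, the difficult case is a large alternating group permuting parts of the vertex set.
If every edge has a rare intersection with some part, we can recurse on much smaller families of edges.
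If no edge does, the edges are words over small alphabets.
A rank argument then shows that statistics of size $m^{O(1)}$ either shrink the group or identify some of the edges.

For Theorem~\ref{thm:fpt} we give up divide and conquer on the input.
If an object is not fixed by the group, it suffices to find \emph{some} proper subgroup containing its stabilizer, because subgroup chains are short.
We find one by passing through a single sequence of equivariant images of the object, each a point in a Cartesian product that is no larger than the previous one.
Every step requires solving the problem only for groups of order $n^{d^{O(1)}}$.
For these groups we give a separate recursion along tensor decompositions, whose overhead is subpolynomial for fixed $d$.

\paragraph{Applications.}
The main consequence of Theorem~\ref{thm:fpt} is the following.

\begin{corollary}\label{cor:degree}
Isomorphism of $n$-vertex graphs of maximum degree $d$ can be tested in time $2^{d^{O(1)}}n^{O(1)}$.
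The same bound holds for the $d$-CR-bounded graphs of \cite{Neuen20}.
\end{corollary}

Theorem~\ref{thm:edges} also yields algorithms for code equivalence and for conjugacy of permutation groups (Corollary~\ref{cor:codes}).

\paragraph{Related Work.}
Several of our tools come from earlier work.
Labeling edges by cosets and recursing on their traces is taken from \cite{SW19}, dynamic programming over subsets from \cite{Luks99}, and the merging of windows in Section~\ref{sec:hypergraphs} from \cite{Miller83}.
Lemma~\ref{lem:words} adapts the rank argument behind the Ray-Chaudhuri--Wilson inequality \cite{RW75}.
Charging work to a retained hierarchy of partitions, as we do in Section~\ref{sec:edges}, is also done in \cite{HJ26}.

Vector stabilizers were computed by means of Clifford theory in \cite{Luks92,LM11}; the time bound in \cite{LM11} is polynomial for each fixed $d$.
Lemma~\ref{lem:basic} is a coarse form of the O'Nan--Scott theorem for quasiprimitive groups \cite{Praeger93}, and Lemma~\ref{lem:orders}(c) uses the normal quotient method for locally primitive graphs (see \cite{PPSS12}).
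Several of the results we cite depend on the classification of finite simple groups.

\paragraph{Structure of the Paper.}
After the preliminaries, Section~\ref{sec:edges} proves Theorem~\ref{thm:edges}.
Section~\ref{sec:vectors}, which is independent of it, gives a fixed-parameter algorithm for vectors and hence for strings.
Section~\ref{sec:hypergraphs} deduces Theorem~\ref{thm:fpt}, and Section~\ref{sec:applications} contains the applications.

\section{Preliminaries}

\subsection{Transporters}

Logarithms are binary, groups act on the right, and $G[X]$ is the group induced by $G$ on $X$.
The \emph{transporter} $\Iso_G(x,x')=\{\gamma\in G\mid x^\gamma=x'\}$ is empty or a coset of the stabilizer $G_x$.
If it is known to lie in $H\gamma$, we may \emph{restrict} to this coset, that is, continue with $H$, $x$ and $(x')^{\gamma^{-1}}$.
After restricting to the transporter of equivariant images of $x$ and $x'$, these images are equal and fixed by the group.
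\emph{Branching over} a subgroup means restricting to each of its cosets in turn and uniting the answers.
Whenever an invariant of $x$ and $x'$ is found to differ, the answer is empty; we do not mention this exit again.

\begin{observation}\label{obs:normal}
Suppose $N\trianglelefteq G$ is transitive on a $G$-set and transporters in $N$ can be computed on this set.
Then so can transporters in $G$.
\end{observation}

Indeed, multiply each generator of $G$ by an element of $N$ so that it fixes $x$.
These products and $N_x$ generate $G_x$.

\subsection{Group Theory}

The class $\Gd$ is closed under subgroups, quotients and extensions.
A permutation group is \emph{quasiprimitive} if all its nontrivial normal subgroups are transitive.
The centralizer of a transitive group is semiregular.
A \emph{minimal block} is an inclusion-minimal block with at least two points, possibly the whole orbit.
A \emph{primitive quotient} is a primitive action on at least two blocks.
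We use the following facts.

\begin{enumerate}[label=(G\arabic*)]
\item\label{g:order} A $\Gd$-group of degree $k$ has order at most $d^{k-1}$.
If it is primitive, its order is at most $k^{O(d)}$ \cite{BCP82,LS99} (see \cite[Section~2]{GNS18}).
\item\label{g:cameron} A primitive $\Gd$-group $P$ of degree $k$ has order $k^{O(\log d)}$, or $A_a^r\le P\le S_a\wr S_r$ acts on $\binom{[a]}{s}^r$, where $5\le a\le d$ and $1\le s\le a/2$.
In the second case this structure can be found in polynomial time \cite[Section~3, Theorem~3.13]{GNS18}.
\item\label{g:scott} In a direct product of nonabelian simple groups, a \emph{strip} is a full diagonal subgroup of the product of some of the factors.
It is self-normalizing in that product.
A subgroup whose projection to each factor is trivial or onto is a direct product of strips on disjoint sets of factors \cite{Scott80}.
We also call these sets strips.
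\item\label{g:rowley} Every automorphism of a nonabelian finite simple group fixes a nontrivial element \cite{Rowley95}.
\end{enumerate}

\subsection{Algorithms}

Actions and representations are given by the images of generators.
For permutation groups the following can be computed in polynomial time \cite{Seress03,KL90}: orders and membership; blocks, stabilizers, kernels and preimages for explicit actions; cores; $A\cap B$ and factorizations of elements of $AB$ when $A$ normalizes $B$; and, in quotient groups, chief series, socles and centralizers of normal subgroups.
A subgroup with a membership test can be found in time polynomial in $n$ and its index.

Over finite fields of characteristic at most $d$, one can compute radicals and simple components of matrix algebras, composition series of modules \cite{Ronyai90}, and module isomorphisms \cite{BL08}, in time polynomial in the input size and $d$.
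The same bound holds for the kernel of a linear representation of a permutation group $G\in\Gd$.
To see this, let $K\trianglelefteq G$ be the part of the kernel found so far.
If the kernel is larger, it contains a nonabelian simple factor of $\Soc(G/K)$ or meets the abelian part of this socle.
The former is tested directly, and the latter by the algorithms for solvable matrix groups of \cite{Luks92}.

\subsection{Labels}

A \emph{label} is a pair $(c,H\gamma)$ consisting of an integer and a coset in $\Gamma$.
The group $\Gamma$ acts on labels by right multiplication.
Suppose we know all transporters in $G\le\Gamma$ between objects $o_1,o_2,\dots$.
We \emph{label} these objects by giving $o_j$ the label $(c,\Iso_G(o_c,o_j))$, where $c$ is least such that this set is nonempty.
An element of $G$ then maps $o_j$ to $o_{j'}$ exactly if it maps the label of $o_j$ to that of $o_{j'}$.

\begin{lemma}\label{lem:family}
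Let $G\le\Gamma$ act on $I$, and let $\ell,\ell'$ assign labels to the elements of $I$.
The set of $\gamma\in G$ with $\ell(i)^\gamma=\ell'(i^\gamma)$ for all $i$ can be computed by two calls to String Isomorphism for $\Gd$-groups on $O((n|I|)^2)$ points.
\end{lemma}

\begin{proof}
The first call matches the integers and the subgroups.
After restricting, $\ell(i)=(c_i,H_i\gamma_i)$ and $\ell'(i)=(c_i,H_i\gamma_i')$, and $i\mapsto(c_i,H_i)$ is constant on $G$-orbits.
On $V\times I$ consider the diagonal action of $G$, the $\Gd$-group $\Lambda=(\prod_iH_i)\rtimes G[I]$, and the permutations $\rho\colon(v,i)\mapsto(v^{\gamma_i},i)$ and $\rho'\colon(v,i)\mapsto(v^{\gamma'_i},i)$.
The condition on $\gamma$ is $\rho\gamma\rho'^{-1}\in\Lambda$.
So we compute the transporter from the graph of $\rho$ to the graph of $\rho'$ in $\Lambda\times G$, acting on $(V\times I)^2$, and project it to $G$.
\end{proof}

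\section{Polynomial Dependence on the Number of Edges}\label{sec:edges}

In this section we may assume $d\le\max\{n,6\}$, and we have the oracle of Theorem~\ref{thm:edges}.
An \emph{instance} consists of a group $G\le\Gamma$, a $G$-invariant window $W\subseteq V$, and two families $\CE,\CE'$ of $m$ distinct subsets of $W$.
Every edge carries a label, which isomorphisms must respect.
The \emph{trace} of an edge $E$ on $W_1\subseteq W$ is $E\cap W_1$.

\subsection{Edges with Few Traces}

\begin{lemma}\label{lem:words}
For all $a,m\ge1$ there is an efficiently computable $t\le a$ such that $[a]$ has at most $(2am^2)^2$ subsets of size at most $t$, and the following holds.
Let $X$ be a set of $m$ words of length $a$.
Suppose that, for $|S|\le t$, the number of pairs in $X^2$ that agree on $S$ depends only on $|S|$.
Then some word of $X$ is distinguished from all others by its restriction to a set of at most $t$ positions.
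\end{lemma}

\begin{proof}
If $\binom ar\le m^2$ for all $r$, then $2^a\le(a+1)m^2$ and we take $t=a$.
Otherwise let $r\le a/2$ be least with $\binom ar>m^2$, and put $t=2r$.
There are at most $2am^2$ sets of size at most $r$, and every set of size at most $t$ is a union of two of them.

For $A\subseteq[a]$ let $\phi_A\in\mathbb R^{\binom{[a]}r}$ be the indicator vector of the $r$-subsets of $A$.
Let $A(x,y)$ be the set of positions where $x$ and $y$ agree.
The $(S,S')$-entry of
\[\sum_{x,y\in X}\phi_{A(x,y)}\phi_{A(x,y)}^{\mathsf T}\]
counts the pairs that agree on $S\cup S'$.
So this matrix is $S_a$-invariant, and hence so is its column space.
That space is the span of the vectors $\phi_{A(x,y)}$ and has dimension at most $m^2<\binom ar$.
For $r\le j\le a-r$, the vectors $\phi_A$ with $|A|=j$ span the whole space \cite{Gottlieb66}.
Therefore any two words agree in fewer than $r$ positions or differ in fewer than $r$ positions.

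Fix $z\in X$.
Among the words at distance less than $r$ from $z$, let $x$ be one of maximum distance.
Let $S$ consist of the positions where $x$ and $z$ differ and of $r$ further positions.
Suppose $y\in X$ agrees with $x$ on $S$.
Then $y$ agrees with $z$ in at least $r$ positions, so it has distance less than $r$ from $z$.
It differs from $z$ wherever $x$ does, and by maximality nowhere else.
Hence $y=x$.
\end{proof}

\begin{lemma}\label{lem:few}
Suppose $G$ acts on $[a]$ as $A_a$ or $S_a$, where $5\le a\le d$.
Let $W=W_1\cup\dots\cup W_a$ with $W_i^\gamma=W_{i^\gamma}$, and suppose $\CE$ and $\CE'$ have at most $d$ traces on each $W_i$.
In time $\poly(n,m)$ with the oracle, the instance can be replaced by one instance with a smaller group or with fewer edges.
\end{lemma}

\begin{proof}
Let $U=\{(i,E\cap W_i)\mid i\in[a],E\in\CE\}$, and define $U'$ likewise.
Number the traces on each $W_i$ and write the $j$-th one on the positions $(i,j,w)$, $w\in W_i$, leaving unused positions blank.
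One oracle call for the group $S_d^a\rtimes G$ yields $\Iso_G(U,U')$.
We restrict to it.
If the group has not shrunk, then $U=U'$ is a $G$-set of size at most $d^2$.

Regard the edges as words of length $a$, and let $t$ be as in Lemma~\ref{lem:words}.
A \emph{face} of $\CE$ is a set $\{(i,E\cap W_i)\mid i\in S\}$ with $E\in\CE$ and $|S|\le t$.
There are $\poly(d,m)$ faces.
For a face $\sigma$ let the object $o(\sigma)$ consist of
\begin{itemize}[nosep]
\item the set $\sigma\subseteq U$ and the number of edges that extend it,
\item the extending edge with its label, if this number is one, and
\item the family of the objects $o(\sigma\cup\{u\})$, indexed by those $u\in U\setminus\sigma$ for which $\sigma\cup\{u\}$ is a face.
\end{itemize}
Define $o'(\sigma)$ in the same way for $\CE'$.
We label all these objects in order of decreasing $|\sigma|$.
Each transporter needed for this is obtained from the oracle and Lemma~\ref{lem:family}, with index set $U$ or a single point.
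Finally we restrict to $\Iso_G(o(\emptyset),o'(\emptyset))$.

Suppose the group has still not shrunk.
Then $o(\emptyset)=o'(\emptyset)$ is $G$-invariant.
The number of pairs of edges that agree on $S$ is the sum of the squared extension counts of the faces over $S$.
It depends only on $|S|$, because $A_a$ is transitive on subsets of each size.
By Lemma~\ref{lem:words}, some edge is the unique extension of a face.
The labeled edges with this property form the same $G$-invariant set in $\CE$ and in $\CE'$.
We delete them.
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Each instance also carries a chain of $G$-invariant partitions of $W$ from $\{W\}$ down to the singletons, which is inherited by recursive calls.
On an orbit $O$, let the $j$-th step of the chain split each class into $k_j$ classes, and put
\[\Phi(O)=\sum_{j\colon k_j>1}(2\log k_j-1),\qquad \Phi=\max_O\Phi(O)\le2\log n.\]
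For an orbit $O'\subseteq O$ of a subgroup, none of the $k_j$ increases.
Hence
\begin{equation}\label{eq:phi}
\Phi(O')\le\Phi(O)-\log(|O|/|O'|).
\end{equation}
Inserting a partition that is new on $O$ lowers $\Phi(O)$ by one.
We show by induction that the recursion tree has at most $d^{\kappa\Phi}m^6$ leaves, for a large constant $\kappa$.
Instances with $m\le2$ are solved directly by the oracle and Lemma~\ref{lem:family}.
For the others we use two operations.

A \emph{split} applies when an isomorphism-invariant property holds for some but not all edges.
We solve the instance for these edges, restrict, and solve it for the rest.
This respects the bound, since $m_1^6+m_2^6\le(m_1+m_2)^6$.

A \emph{fibration} uses an invariant set $W_1\subseteq W$.
The \emph{fiber} of a trace on $W_1$ is the family of labeled edges with this trace, viewed on $W\setminus W_1$.
For every two traces, from either family, whose fibers have equal size, we compute the transporter between the pairs (trace, fiber).
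This takes one oracle call and one recursive call, and no recursion is needed for fibers of size one.
We label these pairs and recurse on the labeled traces, with window $W_1$.
If there is only one trace, the transporter between the two pairs is already the answer, and we compute nothing else.

\step{Case 1: $G$ is intransitive on $W$.}
Let $W_1$ be an orbit.
If the fibers have different sizes, we split.
Otherwise there are $m_1$ fibers of size $m_2$, and we apply the fibration.
If $m_1=1$ or $m_2=1$, it makes a single call.
If not, the bound holds because $4m_1^2m_2^6+m_1^6\le(m_1m_2)^6$.

\smallskip
In the remaining cases $G$ is transitive.
After inserting a partition if necessary, the first step of the chain is a primitive quotient $P$, of degree $k$ say.
We apply \ref{g:cameron}.

\step{Case 2: $|P|\le k^{O(\log d)}=d^{O(\log k)}$.}
We branch over the kernel.
By \eqref{eq:phi}, $\Phi$ drops by at least $\log k$.

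\step{Case 3: $P$ acts on $\binom{[a]}s^r$ with $r\ge2$.}
We branch over the subgroup that fixes each of the $r$ coordinates, which has index at most $d^{r-1}$.
We insert the $r-1$ partitions given by the first $1,\dots,r-1$ coordinates.
Every orbit of the subgroup meets all $k$ blocks, so $\Phi$ drops by at least $r-1$.

\step{Case 4: $P$ acts on $\binom{[a]}s$.}
Let $W_i$ be the union of the blocks whose index contains $i$.
Then $|W_i|\le|W|/2$.
Let $\CE_i$ consist of the edges whose trace on $W_i$ is shared by at most $m/d$ edges.
If all $\CE_i$ are empty, Lemma~\ref{lem:few} applies and we make a single call.
If their union is a nonempty proper subset of $\CE$, we split.

Otherwise, $\gamma$ is an isomorphism exactly if it maps $\CE_i$ to $\CE'_{i^\gamma}$ for all $i$.
We label the $2a$ objects $(i,\CE_i)$ and $(i,\CE_i')$ and apply Lemma~\ref{lem:family}.
Each of the at most $4d^2$ transporters is computed by a fibration along $W_i$ in a coset of the stabilizer $G_i$.
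The call on the traces has potential at most $\Phi-1$.
A fiber of size $\mu\le m/d$ is compared with at most $2m/\mu$ fibers, and the fiber sizes sum to at most $2m$.
So the sum of $\mu^6$ over the calls on fibers is at most $4m^2(m/d)^4$.
The number of leaves is thus at most
\[4d^2\bigl(d^{-\kappa}+4d^{-4}\bigr)\,d^{\kappa\Phi}m^6\le d^{\kappa\Phi}m^6.\]

Every call decreases one of $|G|$, $|W|$ and $m$, and increases none of them.
So the depth is polynomial, and the tree has $n^{O(\log d)}m^{O(1)}$ nodes.
All oracle calls have $n^{O(1)}$ points.
\end{proof}

\section{A Fixed-Parameter Algorithm for Vectors}\label{sec:vectors}

From now on $D$ stands for a quantity of size $d^{O(1)}$, not necessarily the same at each occurrence.
In the \emph{Vector Transporter Problem} (VT) we are given a permutation group $G\in\Gd$ of degree $n$, a $G$-module of dimension $e$ over a finite field of characteristic $p\le d$, and two vectors $v,v'$.
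The task is to compute $\Iso_G(v,v')$.
The \emph{order} of the instance is the order of the linear group induced by $G$.
Subsets of a $G$-set are vectors over $\F_2$, so strings are a special case.
Points of an affine space are vectors in one more dimension.

\begin{theorem}\label{thm:vectors}
VT over $\F_p$ can be solved in time $2^D\poly(n,e)$.
\end{theorem}

If $G$ fixes $v$, the answer is $G$ or empty.
Otherwise it suffices to find a \emph{reduction}: a coset $H\gamma\supseteq\Iso_G(v,v')$ with $G_v\le H<G$.
We restrict to it and repeat.
The number of repetitions is at most the logarithm of the order of the instance.

\subsection{Bounds on Group Orders}

\begin{lemma}\label{lem:orders}
Let $P\in\Gd$.
\begin{enumerate}[label=(\alph*),nosep]
\item If $P$ has degree $k$ and a transitive minimal normal subgroup, then $|P|\le k^D$.
\item If $Q$ is a chief factor of $P$, then $|P:C_P(Q)|\le|Q|^D$.
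\item If $P=\langle A,B\rangle$ is transitive of degree $k$, and a point stabilizer $C$ is a maximal subgroup of both $A$ and $B$, then $|P|\le k^D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The kernel of a primitive quotient is intransitive.
So it meets the transitive minimal normal subgroup trivially, centralizes it, and has order at most $k$.
Now apply \ref{g:order}.

(b) Apply (a) to $Q\rtimes(P/C_P(Q))$ acting on $Q$.

(c) If $A=P$ or $B=P$, then $P$ is primitive.
Otherwise let $N$ be maximal among the normal subgroups with $AN\ne P\ne BN$.
If $N\cap A\not\le C$, then $A=C(N\cap A)\le BN$, and so $BN=P$.
Hence $N\cap A=N\cap C$, and likewise $N\cap B=N\cap C$.
This subgroup is normal in $P$, so it is trivial and $|N|\le k$.

Let $\Omega_1$ and $\Omega_2$ be the coset spaces of $AN$ and $BN$.
Every nontrivial normal subgroup of $P/N$ is transitive on one of them, so $P/N$ is faithful on their union.
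Take a minimal normal subgroup, transitive on $\Omega_1$ say.
By (a), $|P[\Omega_1]|\le k^D$.
If the kernel of $P/N$ on $\Omega_1$ is nontrivial, it contains a minimal normal subgroup that is transitive on $\Omega_2$, and then also $|P[\Omega_2]|\le k^D$.
\end{proof}

A module is \emph{homogeneous} if it is a direct sum of isomorphic irreducible modules.

\begin{lemma}\label{lem:clifford}
Let $M$ be an irreducible $G$-module of dimension $e$ over $\F=\F_{p^f}$.
One can compute in polynomial time a normal subgroup $S(G,M)$ of $G$ such that, if $M$ is homogeneous for it, then $|G[M]|\le f(2e)^D$.
\end{lemma}

\begin{proof}
Let $L=G[M]$ and start with $Z=1$.
Put $C=C_L(Z)$ and $S/Z=\Soc(C/Z)$, and replace $Z$ by the center of $S$.
Repeat until $Z$ no longer grows.
All these groups are normal in $L$.
Let $S(G,M)$ be the preimage of the final $S$, and suppose $M$ is homogeneous for it.

Then $Z$ spans a field $\mathbb K$ of degree at most $e$ over $\F$.
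So $Z$ is cyclic and $|L:C|\le e$.
Moreover $|Z|$ divides $p^{f'}-1$ for some $f'\le fe$, and its prime divisors $q$ are at most $d$.
By lifting the exponent, the $q$-part of $p^{f'}-1$ is at most $p^{2q}$ times the $q$-part of $f'$.
Hence $|Z|\le2^Dfe$.

The group $S$ is a central product of $r$ quasisimple groups and the preimage $R$ of the abelian part of $S/Z$.
An absolutely irreducible constituent of $M$ for $S$ is faithful and is a tensor product over these factors, so $2^r\le e$.
The center of $R$ is $Z$.
Hence coset representatives $x$ for $R/Z$ are eigenvectors for the conjugation action of $R$ on $\End_{\mathbb K}(M)$, with distinct characters $[x,\cdot\,]$.
Thus $|R/Z|\le e^2$ and $|S/Z|\le e^D$.

Finally $C_C(S)=Z$, since otherwise $C_C(S)/Z$ would meet the socle and enlarge the center of $S$.
So an element of $C$ acting trivially on $S/Z$ is determined modulo $Z$ by one of at most $|S/Z|$ homomorphisms $S/Z\to Z$.
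As $S/Z$ is a direct product of chief factors of $C$, Lemma~\ref{lem:orders}(b) gives $|C:Z|\le|S/Z|^D$.
\end{proof}

Call a group \emph{$\delta$-thin} if its chief factors have order at most $2^\delta$.
This property passes to subgroups and quotients.
A primitive $\delta$-thin $\Gd$-group has degree at most $2^\delta$, and hence order at most $2^{D\delta}$.

\begin{lemma}\label{lem:thin}
Let $P$ be a quotient of $G$ with $|P|\le2^\lambda$, where $\lambda\ge d^3$.
A $\lambda^{2/3}$-thin subgroup of $P$ of index at most $2^{D\lambda^{5/6}}$ can be computed in time $2^{D\lambda^{5/6}}\poly(n)$.
\end{lemma}

\begin{proof}
Let $\delta=\lambda^{2/3}\ge\log d!$, and suppose a chief series has a factor $Q$ with $|Q|>2^\delta$.
Then $Q=T^r$ with $T$ simple and $2\le r\le\lambda$.
If $Q$ is nonabelian, $P$ permutes its simple factors transitively.
If $Q$ is abelian and not homogeneous for $S(P,Q)$, then $P$ permutes the homogeneous components transitively.
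In both cases we pass to the kernel of a primitive quotient of this action.
Otherwise we pass to $C_P(Q)$.
The index is at most $(2\lambda)^D$, by \ref{g:order} or Lemma~\ref{lem:clifford}.

Intersect the series with the new group and refine it.
The factor $Q$ breaks into factors of order at most $|Q|^{1/2}$.
So the sum of the squared logarithms of the orders of the factors drops by at least $\delta^2/2$.
This sum starts at no more than $\lambda^2$, so there are at most $2\lambda^{2/3}$ rounds.
\end{proof}

\subsection{States}

\begin{definition}
A \emph{state} consists of a product $\CX=\prod_{i\in I}Y_i$, an action of $G$ on the disjoint union of the $Y_i$ that permutes these sets transitively, and points $y,y'\in\CX$ such that $G$ does not fix $y$.
We fix $i_0\in I$ and write $K=G_{i_0}$, $Y=Y_{i_0}$ and $\bar K=K[Y]$.
The \emph{local problem} is to compute transporters in $K$ between points of $Y$.
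The state is \emph{uniform} if $Y$ is given as the coset space of a subgroup $H<K$.
\end{definition}

The sets $Y_i$ may be exponentially large.
We only store $K$, a transversal, and a description of the $K$-set $Y$.
Note that $|Y|\ge2$, so $|I|\le\log|\CX|$.
For $K\le J\le G$ we write
\[I_J=i_0^J,\qquad Y_J=\prod_{i\in I_J}Y_i,\qquad\bar J=J[Y_J].\]
\emph{Grouping by $J$} means regarding $\CX$ as the product of the translates of $Y_J$.

We \emph{derive} states from $(v,v')$, and from each other, by shrinking the ambient set to an invariant subset containing the first point and by applying equivariant maps.
The transporter can only grow in these steps.
So the transporter of any derived state is a reduction.
For a uniform state with $|I|=1$ it can be read off from the two cosets.

\begin{lemma}\label{lem:uniform}
From any state one can derive a uniform state without increasing $|\CX|$ or $|I|$.
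If $\bar K$ is intransitive, then $|\CX|$ decreases.
This takes polynomial time, $2|I|$ local problems, and $O(|I|)$ transporters between subsets for primitive groups of degree at most $|I|$.
\end{lemma}

\begin{proof}
Use the local problems to find the sets $X$ and $X'$ of indices $i$ for which $y_i$, respectively $y_i'$, lies in the $G$-orbit of $y_{i_0}$.
If $X=I$, shrink every $Y_i$ to its intersection with this orbit.
The stabilizer $H$ of $y_{i_0}$ is a proper subgroup of $K$, since otherwise $G$ would fix $y$.

If $X\ne I$, then $(X,X')$ is a state in $\{0,1\}^I$, and $2^{|I|}\le|\CX|$.
Group it by the stabilizer of a minimal block and repeat.
The number of indices at least halves.
The new local problem concerns subsets under a primitive group, and the new local group is intransitive because it fixes the empty set.
\end{proof}

\begin{definition}
A uniform state is \emph{basic} if $\bar K$ is quasiprimitive and its socle $\Sigma$ has one of the following types:
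\begin{enumerate}[label=(\Alph*),nosep]
\item $\Sigma$ is elementary abelian and regular;
\item $\Sigma=T$ is nonabelian and simple;
\item $\Sigma=T^s$ is nonabelian with $s\ge2$, a point stabilizer in $\Sigma$ is one strip on all $s$ factors, and either $K$ permutes the factors primitively, or $s=2$ and $K$ fixes both.
\end{enumerate}
\end{definition}

In type (A), $\CX$ is an affine space with translation module $\Sigma^I$.
In type (B), $|Y|\le d!$.
In type (C), a point of $Y$ is determined by its stabilizer in $\Sigma$, that is, by a system of isomorphisms between the $s$ factors.
So $y$ is a binary relation on the disjoint union of the simple factors of $\Sigma^I$.
In every type, the points of $\CX$ are therefore encoded equivariantly by vectors of dimension at most $2^D(\log|\CX|)^2$.
The same holds for the points of $Y_J$, with $J$ acting through $\bar J$.

\begin{lemma}\label{lem:basic}
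From a uniform state one can derive a basic state by a surjective map, in polynomial time.
Basic states are left unchanged, and $|\CX|$ decreases if $\bar K$ is not quasiprimitive.
\end{lemma}

\begin{proof}
If a minimal normal subgroup of $\bar K$ is intransitive, replace $Y$ by the set of its orbits.
This at least halves $|\CX|$.
Otherwise $\bar K$ is quasiprimitive.
It has one minimal normal subgroup, or two that are regular, nonabelian and each other's centralizers.
If the socle is abelian we are done, so let $\Sigma=T^s$, with point stabilizer $\Sigma_z$.
We choose a set $F$ of simple factors as follows.
\begin{itemize}[nosep]
\item If there are two minimal normal subgroups, $\Sigma_z$ is the graph of an isomorphism between them. Let $F$ be one of its strips, which has two factors.
\item If there is one, and $\Sigma_z$ does not project onto the factors, let $F$ be a single factor.
\item Otherwise $\Sigma_z$ is a product of strips of size at least two, and these are blocks for $\bar K=\bar K_z\Sigma$. Let $F$ be a minimal block inside a strip.
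\end{itemize}
If $F$ contains all $s$ factors, the state is basic.
If not, the translates of $F$ partition the factors.
Let $Y^F$ be the set of orbits on $Y$ of the product of the factors outside $F$.
Then $|Y^F|>1$, and the natural map from $Y$ to the product of the translates of $Y^F$ is onto, since $\Sigma$ is transitive on that product.
This gives a uniform state with $K$ replaced by $K_F$ and with at least twice as many indices.
As $|I|\le\log|\CX|$, the process ends after polynomially many rounds.
\end{proof}

\subsection{Reduction to Instances of Small Order}

We consider an instance of VT over $\F_p$ and put $h=e\log p$.
All states in this subsection satisfy $|\CX|\le2^h$.
Call an instance of VT \emph{small} if it is over a prime field and has dimension at most $2^Dh^{O(1)}$ and order at most $(2h)^D$.
By \ref{g:order}, the subset problems in Lemma~\ref{lem:uniform} are small.

\begin{proposition}\label{prop:main}
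VT over $\F_p$ can be solved in time $2^D\poly(n,e)$ with an oracle for small instances.
\end{proposition}

We first treat one kind of local problem.
For a basic state and $K\le J\le G$, put $N_J=\bar J\cap\Sigma^{I_J}$.
In types (B) and (C), let $F_J$ be the set of simple factors of $\Sigma^{I_J}$, so that $|F_J|\le h$.
The factors belonging to one index form a \emph{cell}.
The projection of $N_J$ to $\Sigma$ is normal in $\bar K$, so it is a product of simple factors.
By \ref{g:scott}, $N_J$ is a direct product of strips $T_u$, each of which meets a cell at most once.
We call $J$ \emph{connected} if the cells and these strips form a connected hypergraph on $F_J$.

\begin{lemma}\label{lem:connected}
If $J$ is connected and $|J[F_J]|\le h^D$, then transporters in $J$ on $Y_J$ can be computed in time $2^D\poly(n,h)$ with the oracle.
\end{lemma}

\begin{proof}
Consider an element of $\bar J$ that normalizes all factors in $F_J$ and acts as an inner automorphism on one of them.
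It normalizes each strip, and in type (C) it maps a point stabilizer in $\Sigma$ to a $\Sigma$-conjugate.
So being inner propagates along strips and cells to all factors.
Since $C_{\bar K}(\Sigma)=1$, the element lies in $N_J$.
Hence
\[|\bar J:N_J|\le|\Out(T)|\cdot|J[F_J]|\le(2h)^D.\]
In type (B), $N_J$ is a single strip, and one oracle call suffices.

In type (C) we eliminate the strips.
First we branch over the centralizer of one strip, which has index at most $2^Dh$.
From then on, the current group $L\le J$ preserves a nonempty set $U_1$ of strips, and
\[N':=L[Y_J]\cap N_J=\prod_{u\notin U_1}T_u.\]
If $U_1$ contains all strips, then $|L[Y_J]|\le(2h)^D$ and one oracle call finishes the computation.
Otherwise let $U_2$ be the set of strips outside $U_1$ that share a cell with a strip in $U_1$.
It is $L$-invariant, and it is nonempty by connectivity.

For $u\in U_2$ let $\Omega_u$ be the set of pairs $(\alpha,x)$, where $\alpha$ is a factor in $u$, and $x$ is an element of a factor that lies in the cell of $\alpha$ and in a strip of $U_1$.
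A point $z\in Y_J$ gives isomorphisms between the factors in each cell.
Identifying $\alpha$ with $T_u$, we obtain a map $\phi_u^z\colon\Omega_u\to T_u$.
Let $\sim_z$ be the relation on the disjoint union of the $\Omega_u$ that holds between two elements of $\Omega_u$ with the same image under $\phi^z_u$.
The group $N'$ acts trivially on this union.
So computing the transporter between the relations of our two points is a small instance.
We restrict to this transporter, which keeps $N'$ in the group.

If ${\sim_z}={\sim_{z'}}$, then $\phi_u^z$ and $\phi_u^{z'}$ differ by a permutation of $T_u$.
Restricting both maps to the pairs coming from one factor shows that this permutation is an inner automorphism, because point stabilizers in $\Sigma$ are conjugate.
Therefore the normal subgroup $\prod_{u\in U_2}T_u$ acts regularly on the set of tuples $(\phi_u^z)_{u\in U_2}$ with the given relation.
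The other factors of $N'$ act trivially on this set.
By Observation~\ref{obs:normal} we can restrict to the transporter between the two tuples.
The invariant now holds for $U_1\cup U_2$, and we repeat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We have to find a reduction when $v$ is not fixed.

\step{The affine step.}
Let $y$ be a non-fixed point of an affine space over a prime field, and let $0=V_0<\dots<V_r$ be a composition series of the translation module.
Take the least $j$ such that $y+V_j$ is $G$-invariant, and pass to $(y+V_j)/V_{j-1}$.
The image of $y$ is not fixed, and the new translation module $M$ is irreducible.

Start with $K=G$ and $M_0=M$.
While $M_0$ is not homogeneous for $S(K,M_0)$, replace $M_0$ by a homogeneous component and $K$ by its stabilizer.
By Clifford's theorem, $M_0$ remains irreducible for $K$, and $M$ is the direct sum of its translates.
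The affine space is the product of the corresponding quotient spaces, so we have a state.
The translations in $\bar K$ form a submodule of $M_0$.
If it is $M_0$, Observation~\ref{obs:normal} solves the local problem.
If it is zero, the local problem is small by Lemma~\ref{lem:clifford}.
So Lemma~\ref{lem:uniform} yields a uniform state.
It is no larger than the affine space we started with, and it is smaller if $r>1$.

\step{The main loop.}
Apply the affine step to $v$, and then Lemma~\ref{lem:basic}.
Given a basic state, we show how to find either a reduction or a basic state for which $(|\CX|,|I|)$ is lexicographically smaller.
In a basic state, $|\CX|=t^a$ for some integers $t\le d!$ and $a\le h$.
So there are at most $d!\,h^2$ iterations.

If the state has type (A) and $\Sigma^I$ is reducible, we apply the affine step and Lemma~\ref{lem:basic}.
So assume that in type (A) the module $\Sigma^I$ is irreducible.
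Then so is the $J$-module $\Sigma^{I_J}$, for every $J\ge K$.

Call $J$ \emph{free} if $\bar J$ contains the product $M^{I_J}$ of the translates of some minimal normal subgroup $M$ of $\bar K$.
This product is then a transitive minimal normal subgroup of $\bar J$.
If $G$ is free, Observation~\ref{obs:normal} gives the transporter of the state, since transporters in $M^I$ can be computed coordinatewise.
Otherwise, as $K$ is free, a maximal chain from $K$ to $G$ has consecutive members $J'<J$ such that $J'$ is free and $J$ is not.
The group $\bar J$ acts primitively on the $k=|J:J'|$ translates of $I_{J'}$ in $I_J$.
Let $R$ be the kernel of this action.

\step{Case 1: $R=1$.}
Then $|\bar J|\le h^D$.
We group by $J$, which makes the local problem small, and apply Lemmas~\ref{lem:uniform} and~\ref{lem:basic}.
The number $|Y_J|=|Y_{J'}|^k$ does not divide $k!$, because no $k$-th power of a prime does.
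So $\bar J$ is intransitive, and $|\CX|$ decreases.

\step{Case 2: $R\ne1$.}
Let $X\le R$ be a minimal normal subgroup of $\bar J$, and let $W=M^{I_{J'}}$ witness that $J'$ is free.
The image of $X$ in $\bar{J'}$ is normal and is a direct power of a simple group.
Hence it lies in the product of $W$ and its centralizer.
An element centralizing $W$ fixes every index in $I_{J'}$ and acts on each coordinate as an element of $C_{\bar K}(M)\le\Sigma$.
So the image lies in $\Sigma^{I_{J'}}$.
Conjugating by $J$ gives $X\le N_J$, and thus $N_J\ne1$.

In type (A), irreducibility would make $J$ free.
So the type is (B) or (C).
Choose a strip $u$ of $N_J$ containing a factor $\alpha$ in the cell of $i_0$.
It has at least two factors, since otherwise $J$ would be free.
Put $C=K_\alpha=J_\alpha$.
We define a group $L$ with $K<L\le J$.

\begin{enumerate}[label=(\roman*)]
\item Suppose $u$ contains another factor from the $J$-orbit of $\alpha$.
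Then the stabilizer $J_u$ properly contains $C$.
Let $B\le J_u$ be a minimal overgroup of $C$, and let $L=\langle K,B\rangle$.
As $u$ meets each cell at most once, $B\not\le K$.
If $C=K$, then $L=B$ is primitive on $I_L$, and $L[F_L]\cong L[I_L]$.
If $C\ne K$, then $C$ is maximal in $K$, $L$ is transitive on $F_L$, and Lemma~\ref{lem:orders}(c) applies.
Either way, $|L[F_L]|\le h^D$.
\item Otherwise $s=2$, the group $J$ has two orbits on $F_J$, and every strip has one factor from each.
Map $i$ to $i'$ if the first factor of $i$ and the second factor of $i'$ form a strip.
This is a fixed-point-free permutation of $I_J$ that commutes with $J$.
Let $L$ be the stabilizer in $J$ of the cycle through $i_0$.
It acts regularly on this cycle, so $|L[F_L]|\le h$.
\end{enumerate}

Let $N^*\trianglelefteq\bar L$ be the group induced by $N_J$ on $Y_L$.
Its strips are the nonempty intersections of $F_L$ with the strips of $N_J$.
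Together with the cells they connect $F_L$.
In (ii) this is clear, and in (i) the component of $\alpha$ is invariant under both $K$ and $B$.
Since $N_L$ contains and normalizes $N^*$, and strips are self-normalizing, factors in a common strip of $N^*$ lie in a common strip of $N_L$.
So $L$ is connected.
We group by $L$, solve the local problems by Lemma~\ref{lem:connected}, and apply Lemmas~\ref{lem:uniform} and~\ref{lem:basic}.

This decreases $|\CX|$ unless $\bar L$ is quasiprimitive on $Y_L$, so assume that it is.
In (i) with $C=K$, the strip $u$ induces a simple normal subgroup of $\bar L$.
The socle of $\bar L$ is then $T$, or $T\times T$ with both factors regular and normal.
So the grouped state is basic, and it has fewer indices.

In the other cases the type is (C), and $F_L$ is covered by strips of $N^*$ of size at least two.
Hence
\[|N^*|\le|T|^{|F_L|/2}\le|T|^{|F_L|-|I_L|}=|Y_L|.\]
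As $N^*$ is transitive, equality holds throughout and $N^*$ is regular.
All cells and strips then have size two, so they form a single cycle.
Composing the isomorphisms along this cycle gives an automorphism of $T$ whose fixed subgroup is isomorphic to a point stabilizer in $N^*$.
This subgroup is nontrivial by \ref{g:rowley}, a contradiction.
\end{proof}

Small instances can be solved by listing the linear group.
This gives a first, weak bound.

\begin{corollary}\label{cor:weak}
VT over $\F_p$ can be solved in time $(2e)^D\poly(n)$.
\end{corollary}

\subsection{Solving Instances of Small Order}

We now improve on listing the group.
For thin groups, the weak bound already allows us to finish from any uniform state.

\begin{lemma}\label{lem:climb}
Suppose $G$ acts on a uniform state through a $\delta$-thin group of order at most $2^\lambda$.
Then a uniform state with one index can be derived in time $(2^{\delta+1}\lambda)^D\poly(n,|I|)$.
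\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:basic} to the $K$-set $Y$, regarded as a product with one index.
It maps $Y$ onto a set without fixed points whose elements are vectors of dimension at most $2^D\lambda^2$.
Replace each $Y_i$ by this image.
Group by a minimal overgroup $J$ of $K$, for which $|J:K|\le2^\delta$.
The local problem is an instance of VT in the induced module, of dimension at most $2^{\delta+D}\lambda^2$.
The subset problems in Lemma~\ref{lem:uniform} have dimension at most $2^\delta$.
Solving both by Corollary~\ref{cor:weak}, we get a uniform state with at most half as many indices, and we repeat.
\end{proof}

\begin{proposition}\label{prop:small}
Instances of VT of order at most $2^\lambda$ over a field $\F$ can be solved in time $2^{D\lambda^{5/6}}\poly(n,e,\log|\F|)$.
\end{proposition}

\begin{proof}
Put $\delta=\lambda^{2/3}$ and $\theta=\lambda^{5/6}$.
Increasing $\lambda$ if necessary, we assume $\lambda\ge d^3$ and $\lambda2^\delta\le2^{\theta/2}$.
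We branch once over the subgroup from Lemma~\ref{lem:thin}.
All groups induced afterwards are sections of it, so they are $\delta$-thin and have order at most $2^\lambda$.
We describe how to find one reduction, using recursive calls to VT.

\step{Step 1: decomposing the module.}
As in the affine step, pass to a non-fixed point of an affine space with irreducible translation module.
Taking its endomorphism field as $\F$ makes this module absolutely irreducible.
We maintain a state with $b$ indices in which $Y$ is an affine space over an absolutely irreducible $K$-module $M$ of dimension $e_0$.
Initially $b=1$.

Let $N_0<\dots<N_q=\bar K$ be the preimages of a chief series of $K[M]$.
Suppose that one of these groups, or $S(K,M)$, spans a subalgebra of $\End(M)$ whose center is larger than $\F$.
This center is a product of isomorphic fields.
Extend the scalars to that field, replace $M$ by a homogeneous component and $K$ by its stabilizer, and repeat with a new chief series.
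By Clifford's theorem the new module is absolutely irreducible.
The maps involved are injective, so $y$ remains non-fixed.
The number of components is at least the degree of the extension.
Hence $be_0\le e$ throughout, and $\dim_{\F_p}M$ does not increase.

At the end, the span $\CA_t$ of each $N_t$ is a full matrix algebra over $\F$, and $M$ is homogeneous for $S(K,M)$.
If $e_0\le2^\theta$, then $|K[M]|\le2^{D\theta}\log|\F|$ by Lemma~\ref{lem:clifford}.
In this case we solve the local problem by branching over the kernel of $K$ on $M$, which acts by translations.
Lemmas~\ref{lem:uniform} and~\ref{lem:climb} then give a reduction.
From now on let $e_0>2^\theta$.

\step{Step 2: from points to subspaces.}
Let $\CB_t$ be the centralizer of $\CA_t$ in $\End(M)$, and let $t_0<q$ be the largest index with $\lambda\dim\CA_{t_0}<e_0$.
We have $\dim\CA_{t+1}\le2^\delta\dim\CA_t$ and $\dim\CA_t\cdot\dim\CB_t=e_0^2$.
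So for all $t\ge t_0$,
\begin{equation}\label{eq:dims}
|N_t[M]|\ge\dim\CA_t\ge\frac{e_0}{\lambda2^\delta}\ge2^{\theta/2}
\qquad\text{and}\qquad\dim\CB_t\le\lambda2^\delta e_0.
\end{equation}
For $z\in Y$ let $U$ be the span of the vectors $z^x-z$ with $x\in N_{t_0}$.
This is an $N_{t_0}$-submodule.
It is generated by at most $\lambda$ vectors, one for each generator of $N_{t_0}$, so $U\ne M$.
Since $N_{t_0}$ is normal and acts nontrivially on $M$, it fixes no nonzero vector.
So $U=0$ for at most one point $z$, and we map that point to a symbol $*$.

For any other point, start with $t=t_0$ and consider the algebra
\[\CC=\{\beta\in\CB_{t+1}\mid U\beta\subseteq U\}.\]
If $\Rad(\CC)\ne0$, then $M\Rad(\CC)$ is a proper nonzero $N_{t+1}$-submodule.
We replace $U$ by it, increase $t$, and repeat.
As $M$ is irreducible for $N_q$, this stops at some $t<q$ with $\CC$ semisimple.
We map $z$ to $(t,U)$.

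This map is $K$-equivariant, and we apply it in every coordinate.
Not all coordinates of $y$ are mapped to $*$, since $y$ is not fixed.
No proper nonzero subspace of $M$ is $K$-invariant.
So the image of $y$ is not fixed, and we have derived a state.
By Lemmas~\ref{lem:uniform} and~\ref{lem:climb}, it remains to solve $2b$ local problems, each asking for a transporter from some $(t,U)$ to some $(t,U')$.

\step{Step 3: from subspaces to projections.}
With $\CD=\CA_{t+1}\cap\CB_t$ we have
\[\End(M)=\CA_t\otimes\CD\otimes\CB_{t+1}.\]
Let $K'$ be the centralizer of $\CD$ in $K$, and let $Q=N_{t+1}/N_t$.
By the Skolem--Noether theorem, each $x\in N_{t+1}$ acts as $a_xu_x$ with $a_x\in\CA_t^\times$ and $u_x\in\CD^\times$.
The line $\F u_x$ depends only on the image of $x$ in $Q$, and these lines span $\CD$.
An element of $C_K(Q)$ multiplies the $u_x$ by the values of a homomorphism $Q\to\F^\times$.
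So Lemma~\ref{lem:orders}(b) gives $|K:K'|\le2^{D\delta}$, and we branch over $K'$.
Again by Skolem--Noether, every $\gamma\in K'$ acts as $a\beta$ with $a\in\CA_t^\times$ and $\beta\in\CB_{t+1}^\times$.
In particular $U\gamma=U\beta$.

We look for some $\beta_0\in\CB_{t+1}^\times$ with $U\beta_0=U'$.
This is a module isomorphism problem on $U\oplus M$, whose operators are the projection onto $U$, the inclusion $U\to M$, and the generators of $N_{t+1}$ acting on $M$.
If there is no such $\beta_0$, the transporter in $K'$ is empty.

The algebra $\CA_t\otimes\CC$ is semisimple and preserves $U$.
So there is a projection $\pi$ onto $U$ that commutes with it, and we find one by solving linear equations.
Note that $\pi\in\CB_t$.
We claim that
\[\Iso_{K'}(U,U')=\Iso_{K'}(\pi,\beta_0^{-1}\pi\beta_0),\]
where $K'$ acts on $\CB_t$ by conjugation.
Indeed, if $U\gamma=U'$, then $\beta\beta_0^{-1}\in\CC$ commutes with $\pi$, and therefore $\gamma^{-1}\pi\gamma=\beta^{-1}\pi\beta=\beta_0^{-1}\pi\beta_0$.
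The converse follows by taking images.
The right-hand side is an instance of VT in the module $\CB_t$, which we solve recursively.

\step{Running time.}
The group $N_t$ acts trivially on $\CB_t$.
By \eqref{eq:dims}, the order drops by a factor of at least $2^{\theta/2}$ in each recursive call.
So the depth is at most $2\lambda^{1/6}$.
One instance needs at most $\lambda$ reductions.
Each makes at most $2b\cdot2^{D\delta}$ calls of dimension at most $\lambda2^\delta e/b$.
Thus the sum of the dimensions grows by a factor of at most $2^{D\delta}$ per level, and the largest dimension over $\F_p$ grows by a factor of at most $\lambda2^\delta$.
Since $\delta\lambda^{1/6}=\theta$, the number of calls and the work in each are both at most $2^{D\theta}\poly(n,e,\log|\F|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vectors}]
Answer the oracle calls of Proposition~\ref{prop:main} by Proposition~\ref{prop:small}, with $\lambda=D\log(2h)$.
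For all $x,y\ge1$ we have
\begin{equation}\label{eq:absorb}
yx^{5/6}\le x+y^6.
\end{equation}
Taking $x=\log(2h)$ shows that $2^{D\lambda^{5/6}}\le2^Dh$ after enlarging $D$.
\end{proof}

\section{From Strings to Hypergraphs}\label{sec:hypergraphs}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
By Theorem~\ref{thm:vectors}, String Isomorphism and the problem of Lemma~\ref{lem:family} can be solved in time $2^D$ times a polynomial.
We consider a slightly more general problem than the one in the theorem.
A group $G\le\Gamma$ acts on a disjoint union of alphabets $A_i$, $i\in I$, and permutes them.
Here $|I|\le n$ and $|A_i|\le\max\{2,m\}$.
We want the transporter between two sets $\CE,\CE'\subseteq\prod_iA_i$ of size $m$.
Hypergraphs are the case $I=V$ and $A_i=\{0,1\}$.

Let $\FB$ be a $G$-orbit of pairwise disjoint subsets of $I$.
For $B\in\FB$ let $\CE[B]$ be the set of restrictions of the words of $\CE$ to $B$.
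Suppose we can solve the problem for $G_B$ on the index set $B$.
Then we can label the sets $\CE[B]$ and $\CE'[B]$, and by Lemma~\ref{lem:family} restrict to the elements that map $\CE[B]$ to $\CE'[B^\gamma]$ for all $B$.
Afterwards the group permutes the sets $\CE[B]=\CE'[B]$.
We replace each $B$ by one index with alphabet $\CE[B]$, which leaves the transporter unchanged.
We call this \emph{merging} $\FB$.

If $G[I]$ is trivial, we merge two indices at a time.
The problem for at most two fixed indices concerns subsets of $A_i\times A_j$, so Theorem~\ref{thm:vectors} solves it.
If $G[I]$ is nontrivial, we merge the translates of a minimal block.
Repeating this reduces any instance to one with trivial action and polynomially many in which the action on the indices is a primitive section of $G[I]$.

If $G[I]$ is $\delta$-thin, these sections have order at most $2^{D\delta}$, and we branch over their kernels.
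So such instances take time $2^{D\delta}(n+m)^{O(1)}$.
If $G[I]$ is primitive, its order is at most $2^\lambda$ with $\lambda=D\log(2n)\ge d^3$.
We branch over the $\lambda^{2/3}$-thin subgroup from Lemma~\ref{lem:thin}.
This takes time $2^{D\lambda^{5/6}}(n+m)^{O(1)}$, which is $2^D(n+m)^{O(1)}$ by \eqref{eq:absorb}.
The general case follows by the reduction in the previous paragraph.
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Isomorphism of graphs of maximum degree $d$ reduces to String Isomorphism for $\Gd$-groups, in polynomial time independent of $d$ \cite{Luks82}, \cite[Theorem~8.1]{GNS18}.
Isomorphism of $d$-CR-bounded graphs reduces in polynomial time to Hypergraph Isomorphism for $\Gd$-groups \cite[Section~5]{Neuen20}.
Apply Theorem~\ref{thm:fpt}.
\end{proof}

\begin{corollary}\label{cor:codes}
Equivalence of binary linear codes of length $n$ and dimension $k$ can be tested in time $n^{O(\log n)}2^{O(k)}$.
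Conjugacy of subgroups $A,B\le S_n$ can be tested, and the normalizer of $A$ computed, in time $n^{O(\log n)}|A|^{O(1)}$.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:edges}.
For codes, the edges are the supports of the codewords.
For groups, the edges are the graphs of the group elements, and $S_n$ acts diagonally on $[n]^2$.
\end{proof}

\section{Conclusion}

We solved the Hypergraph Isomorphism Problem for $\Gd$-groups in time $n^{O(\log d)}m^{O(1)}$, using \cite{HJ26} for strings, and in time $2^{d^{O(1)}}(n+m)^{O(1)}$.
Can it be solved in time $2^{(\log d)^{O(1)}}(n+m)^{O(1)}$?
Our second algorithm does not achieve this because it enumerates simple groups of order up to $d!/2$.
It also remains open whether the two bounds can be achieved for canonization.

\end{document}
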